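# Nonlinear Landau damping near the Maxwellian for the unscreened Vlasov–Poisson system on ℝ³

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Maxwellian is nonlinearly asymptotically stable for the Vlasov–Poisson system on $\mathbb R^3\times\mathbb R^3$ with the Coulomb interaction. The perturbations are small and localized, have finitely many derivatives, and carry no total charge, dipole moment or momentum. The field decays like $t^{-3/2}$, its energy tends to zero, and the distribution scatters to free transport.

## 1. Introduction

Consider
$$\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=0,\qquad E=\nabla\Delta^{-1}\rho,\qquad \rho=\int F\,dv-1 \tag{1.1}$$
on $\mathbb R^3\times\mathbb R^3$. Write $F=\mu+f$, where $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$.

**Theorem.** *There are positive constants $N_0,\varepsilon_0,c,C$ with the following property. Let $0<\varepsilon\le\varepsilon_0$, and suppose that*
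$$|\partial_{x,v}^\alpha f_0|\le\varepsilon\langle x\rangle^{-N_0}\langle v\rangle^{N_0}\mu(v)\quad(|\alpha|\le N_0),\qquad \iint(1,x,v)f_0\,dx\,dv=0. \tag{1.2}$$
*Then (1.1) has a global classical solution with $F(0)=\mu+f_0$. It satisfies*
$$|E(t,x)|+|\rho(t,x)|\le C\varepsilon\langle t,x\rangle^{-3/2},\qquad \lim_{t\to\infty}\|E(t)\|_{L^2}=0,$$
*and there is a function $F_\infty$ with*
$$\sup_{x,v}|F(t,x+tv,v)-F_\infty(x,v)|\le C\langle t\rangle^{-c}.$$

No symmetry is assumed. The moment conditions make the initial Coulomb tail $O(|x|^{-4})$, and the proof uses them. We do not treat other equilibria or optimize $N_0$.

**Previous results.** Nonlinear Landau damping is known on the torus (Mouhot–Villani [13]). It is also known in the whole space for screened interactions (Bedrossian–Masmoudi–Mouhot [2], Han-Kwan–Nguyen–Rousset [5]). Both settings have a uniform Penrose condition, which fails for (1.1).

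For (1.1), the *linearized* field splits into Langmuir waves and a phase-mixed part. See [3] for the Maxwellian, [6, 10] for analytic equilibria, and [15] for general radial ones. Li–Nguyen–Xue [12], the starting point of this work, prove pointwise $t^{-3/2}$ bounds and scattering for the linearization at compactly supported equilibria.

To our knowledge, *nonlinear* stability for (1.1) was known for only one nonzero homogeneous state, the Poisson equilibrium $c\langle v\rangle^{-4}$. This is due to Ionescu–Pausader–Wang–Widmayer [9]; see also [14], and [8] in two dimensions. Its waves are damped at rate $|k|$, whereas the Maxwellian rate is about $e^{-1/(2|k|^2)}$. T. T. Nguyen [16] treated undamped waves in a different model, the relativistic Vlasov–Klein–Gordon system. The Maxwellian problem is listed as open in [20].

**Method.** A particle that resonates with the wave at time $t$ receives a velocity kick of size $\varepsilon/t$. After a further time $t$, this changes the Jacobian of the flow by $O(\varepsilon)$, so the problem is critical. We use two new estimates.

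1. The nonlinearity is Lipschitz in a space-time $L^2$ norm, with a decaying constant (Section 4). Weakly damped waves have few resonant particles, and echoes require two wave vectors to be parallel.
2. The Vlasov flow propagates regularity along the level sets of the wave phase, despite the resonance (Section 5).

These are combined in the manner of Tartar's nonlinear interpolation [19]. We also borrow the Lagrangian method of [1, 5], the moment formulation of [14], velocity averaging [4], and Klainerman's vector fields [11].

## 2. Setting

### Conventions

Write $p=(t,x)$ and $y=x/t$, and let $\zeta=(\tau,k)$ be dual to $p$. Put
$$\nabla=\nabla_x,\qquad \partial=\nabla_{t,x},\qquad D_v=\partial_t+v\cdot\nabla,\qquad \mathbb Q=\nabla\Delta^{-1}\operatorname{div}.$$
Multipliers are identified with their symbols. Fix a smooth $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and put $P_{\le\lambda}=\chi(|k|/\lambda)$. The numbers $R,S,T$ are dyadic. The functions $\chi_T$ form a smooth partition of unity on $\mathbb R^4$, with $T/2\le\langle p\rangle\le2T$ on their supports.

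Proposition 4.1 gives an absolute constant $c_0\in(0,1)$. Set
$$\sigma=c_0/1000,\qquad a=2+\sigma,\qquad c_1=c_0\sigma/4.$$
Then choose, in order, $\eta\ll c_1$, $N=\lceil\eta^{-3}\rceil$, $N_0$ large, and $\varepsilon_0$ small.

When working at scale $T$, put $\Lambda=T/\varepsilon$. We write $A\lessapprox B$ for $A\le\Lambda^{C\eta}B$, where $C$ is independent of $\eta$ and $N$. This absorbs constants and logarithms.

A term is *negligible* if it is $O(\Lambda^{-100})$, multiplied in linear estimates by the norm of the input. We discard two kinds of negligible terms without comment: velocities $|v|\ge\log\Lambda$, and tails of rapidly decaying kernels beyond $\Lambda^{\eta^2}$ times their width.

### A fixed point formulation

Let $E$ be a gradient field vanishing for $t<0$, and let $F=\mu+f$ solve the Vlasov equation in this field with datum $\mu+f_0$. Let $D_vf^L=-E\cdot\nabla_v\mu$ with $f^L(0)=0$. Then $g=f-f^L$ satisfies $D_vg=-E\cdot\nabla_vf$. Define
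$$\mathcal M(E)=(M_0,M_2)=1_{t\ge0}\Big(\int g\,dv,\ \int v\otimes v\,g\,dv-E\otimes E+\tfrac12|E|^2I\Big).$$

By (1.2), there are matrices $B_0,B_1$ of size $O(\varepsilon)$, smooth and decaying to high order, with
$$\operatorname{div}\operatorname{div}B_0=\int f_0\,dv,\qquad \operatorname{div}B_1=-\int vf_0\,dv.$$
Put $M^{\rm in}=(0,\delta'(t)B_0+\delta(t)B_1)$. Finally, define
$$(K,K')=\int_0^\infty e^{-i\tau t-|k|^2t^2/2}\,(t,\ 3t-|k|^2t^3)\,dt,\qquad D=1+K,$$
$$HM=D^{-1}(KM_2-K'M_0I),\qquad \mathcal G=\mathbb Q\operatorname{div}H.$$
For $k\ne0$, the function $D$ has no zeros in $\operatorname{Im}\tau\le0$ [17]. Thus $H$ is causal.

**Lemma 2.1.** *If $E=\mathcal G(\mathcal M(E)+M^{\rm in})$ and $E,\nabla E$ are bounded, then $F$ solves (1.1).*

*Proof.* Put $\tilde\rho=\operatorname{div}E$. Computing $\int f^Ldv$ gives $\rho=M_0-K\tilde\rho$. The first two moment equations for $g$ give
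$$\operatorname{div}\operatorname{div}(M_2+M_2^{\rm in})=\partial_t^2M_0+\operatorname{div}((\rho-\tilde\rho)E).$$
Two integrations by parts give $K\partial_t^2-K'\Delta=1$. Hence
$$\tilde\rho-\rho=K\operatorname{div}((\rho-\tilde\rho)E).$$
The kernel of $K\operatorname{div}$ is bounded in $L^1_x$, so $\rho=\tilde\rho$ by Gronwall's inequality. ∎

### The linear kernel

Let $\phi(\zeta)$ be an even cutoff, equal to one near $(\pm1,0)$ and with small support. Put $\Pi_v=\chi(|\tau+k\cdot v|/\eta)$.

The next proof produces a smooth radial function $\omega(k)=1+\frac32|k|^2+O(|k|^4)$. For a small $y_0$ and $|y|\le10y_0$, solve $y=\nabla\omega(k)$ and put
$$\psi=k\cdot x-t\omega(k),\qquad \varpi(y)=k/\omega(k).$$
There $\varpi'$ is close to $I/3$. Extend $\varpi$ to a radial $C_c^\infty$ vector field, and set
$$L=t(\nabla+\varpi(y)\partial_t).$$
Then $L\psi=0$.

**Lemma 2.2.**

1. *One has $|\partial_\zeta^\alpha((1-\phi)H)|\lesssim|\zeta|^{-|\alpha|}\langle\zeta\rangle^{-2}$. For $|x|\gg\langle t\rangle$, the kernel of $(1-\phi)H$ gains arbitrary powers of $\langle t\rangle/|x|$.*
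2. *One has $\phi H=\partial_tG*$, where $G=\operatorname{Re}(t^{-3/2}e^{i\psi}\mathfrak a)$ modulo a Schwartz function. The amplitude is supported in $t\ge1$, $|y|\le y_0$, and $|\partial^\alpha\mathfrak a|\lesssim t^{-(1-\eta)|\alpha|}$. The spatial transform $\widehat G(t,k)$ is bounded, and tends to zero as $t\to\infty$ if $k\neq0$.*
3. *Near $\operatorname{supp}\phi$, on the support of $\Pi_v$, one has $|D|\gtrsim\mu(v)^{1+10\eta}$.*

*Proof.* The kernels of $K$ and $K'$ are $1_{t>0}t^{-2}\mu(y)$ and $1_{t>0}t^{-2}|y|^2\mu(y)$. So both symbols are homogeneous of degree $-2$ and smooth off the origin. Moreover,
$$K(\tau,0)=-\tau^{-2},\qquad K(0,k)=|k|^{-2},\qquad \operatorname{Im}K=-\sqrt{\pi/2}\,\tau|k|^{-3}e^{-\tau^2/(2|k|^2)}.$$
Thus $K$ never vanishes, and $D$ vanishes only at $(\pm1,0)$. This gives the symbol bounds. It also gives (3), because there $\tau^2/|k|^2\le(1+10\eta)|v|^2$.

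Near $(1,0)$, the function $D=1-\tau^{-2}-3|k|^2\tau^{-4}+O(|k|^4)$ is smooth in $(\tau,|k|^2)$. Apply Malgrange's preparation and division theorems [7, §7.5]. They write $D$ as a nonvanishing smooth multiple of $\tau-\omega(k)-i\gamma(k)$. They write $H/(i\tau)$ as a smooth function plus a simple fraction with this denominator and a numerator smooth in $k$.

Setting $\tau=\omega$ shows that $\gamma\sim-\operatorname{Im}K(\omega,k)>0$. So $\gamma$ varies by a bounded factor on balls of radius $|k|^4$. Interpolation with its bounded high derivatives gives $|\partial^\alpha\gamma|\lesssim\gamma^{1-\eta}$, and hence $|\partial_k^\alpha e^{-t\gamma}|\lesssim t^{\eta|\alpha|}$. Stationary phase now gives (2).

By causality, the kernel of $(1-\phi)H$ decays rapidly in $t<0$. Taylor expansion at $t=0$ completes (1). ∎

### Norms

Put $\theta=\frac12-\eta$ and $\Upsilon=\min(1,|\zeta|)^\theta\langle k\rangle^{-1/4}$. With $\|\cdot\|_2$ the norm of $L^2(\mathbb R^4)$, define
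$$\|m\|_{\mathcal X}=\|\Upsilon m\|_2,\qquad \|u\|_*=\|\Upsilon^{-1}u\|_2,$$
$$\|E\|_{\mathcal Y_T}=\|\chi_T(1-\phi)E\|_*+\|\chi_T\phi DE\|_2+T^{-1}\|\chi_T\phi E\|_2,$$
$$\|M\|_{\mathcal X^b}=\sup_TT^b\|\chi_TM\|_{\mathcal X},\qquad \|E\|_{\mathcal Y^b}=\sup_TT^b\|E\|_{\mathcal Y_T}.$$
The first two norms are dual, and multiplication by $\chi_T$ is uniformly bounded on both. For functions supported at scale $T$, inserting or removing the low-frequency weight costs at most $T^\theta$, by Hardy's inequality.

## 3. Particles in admissible fields

Let $0<\beta\le1/100$. A gradient field vanishing for $t<0$ is **$\beta$-admissible** if $E=\partial_tW+E^\flat$, where $W$ is supported in $t\ge1$, $|y|\le4y_0$, and for $|\alpha|\le10$,
$$\langle p\rangle^{3/2}|\partial^\alpha W|+\langle p\rangle^{1+\beta}|L\partial^\alpha W|+\langle p\rangle^{2+\beta}|\nabla^\alpha E^\flat|\le\varepsilon^{1/2}, \tag{3.1}$$
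$$|\Pi_v\partial^\alpha W|\le\varepsilon^{1/2}\langle p\rangle^{-3/2-\beta}\qquad\text{if }\mu(v)\ge\langle p\rangle^{-1/20}. \tag{3.2}$$
This class is convex.

On a line $\ell(s)=x_0+sv$, put $r=1-v\cdot\varpi(\ell(s)/s)$. Then
$$D_v=r\partial_t+v\cdot L/s. \tag{3.3}$$
Inside the cone $|y|\le10y_0$, one has $r\ge\frac12$ if $|v|\le1$, and $r'\sim-|v|^2/s$ if $|v|\ge1$. So a line has at most one *resonance* $r=0$ in this cone.

**Lemma 3.1.** *Let $u$ be supported in $|y|\le5y_0$, and let $I\subset[S,2S]$ be an interval. With suprema taken along the segment,*
$$\Big|\int_I\partial_tu(s,\ell(s))\,ds\Big|\lesssim S^{1/2}\sup(|u|+|\partial_tu|)+\log(2S)\sup|Lu|.$$
*If $|r|\ge r_0$ on the part of the segment in that cone, the first term can be replaced by $r_0^{-1}\sup|u|$.*

*Proof.* The set $|r|\le S^{-1/2}$ has length $O(S^{1/2})$. On its complement, substitute $\partial_tu=r^{-1}(D_vu-v\cdot Lu/s)$. Integrate the $D_v$ term by parts and use the bounds on $r$ above. ∎

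Say that $u$ *has kicks of size $B$* if $|\int_Iu(s,\ell(s))ds|\le B/S$ for all lines $\ell$ and intervals $I\subset[0,2S]$ on which $\langle s,\ell(s)\rangle\ge S/2$. By Lemma 3.1, an admissible field and its first nine spatial derivatives have kicks of size $O(\varepsilon^{1/2})$.

For a trajectory $(X,V)$, put
$$d_0=\inf_{s\ge0}\langle s,X(s)\rangle,\qquad d(s)=\max(d_0,s).$$

**Lemma 3.2.** *Let $E$ be $\beta$-admissible.*

(a) *If $u$ and $\nabla u$ have kicks of size $B$, then $|\int_s^tu(s',X(s'))ds'|\lesssim B/d(s)$ for $0\le s\le t$.*

(b) *Suppose $Y'=U+f_1$ and $U'=(Y\cdot\nabla)E(s,X)+f_2$, with $Y(t)=U(t)=0$. If $|f_1(s)|+|\int_s^tf_2|\le B/d(s)$, then on $[0,t]$,*
$$|Y|+d(|Y'|+|U|)\lesssim B\langle t\rangle^{C\varepsilon^{1/2}}\log(2+t).$$

(c) *For $\langle p\rangle\lessapprox T$, the numbers $d_0$ and $\langle x-tv\rangle$ agree up to logarithmic factors, and*
$$|f|+|\nabla_xF|\lessapprox\varepsilon^{1/2}\mu/d_0,\qquad |\nabla_vf|\lessapprox\varepsilon^{1/2}\mu\,(1+t/d_0).$$

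(d) *For $\langle p\rangle\sim T$, one has $\int\langle v\rangle^4(|f|+|\nabla_xf|)\,dv\lessapprox\varepsilon^{1/2}T^{-1-\beta}$.*

*Proof.* On each of the intervals $[0,d_0],[d_0,2d_0],\dots$, write $X=\ell+Y$ with $\ell$ a tangent line. Let $J(s,z)$ be a primitive in $s$ of $u(s,\ell(s)+z)$. Then
$$u(s,X)=\frac d{ds}J(s,Y)-\nabla_zJ\cdot Y'.$$
For $u=E$, a continuity argument gives $|Y'|\lesssim\varepsilon^{1/2}/d$. The same identity then gives (a).

In (b), integrate $(Y\cdot\nabla)E$ by parts and use (a). This gives
$$d(s)|Y'(s)|\lesssim B+\varepsilon^{1/2}\int_s^t|Y'|,$$
and Gronwall's inequality applies.

By (a), $X-sV$ changes by $O(\varepsilon^{1/2})$ on each interval above. This compares $d_0$ with $\langle x-tv\rangle$. The rest of (c) follows from (a), (b), the formula $F=F_0(X(0),V(0))$, and the identities
$$\tfrac d{ds}\nabla_vF=-\nabla_xF,\qquad \tfrac d{ds}\nabla_xF=-\nabla E\cdot\nabla_vF \tag{3.4}$$
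along trajectories.

In (d), part (c) suffices when $\mu(v)\le T^{-1/40}$ or $d_0\le T^{1/2}$. For the other velocities, write
$$\partial_tW=\partial_t\Pi_vW+D_v\big(D_v^{-1}(1-\Pi_v)\partial_tW\big).$$
The multiplier $D_v^{-1}(1-\Pi_v)$ has an integrable, rapidly decaying kernel. By (3.2) and Lemma 3.1, the kicks of $E$ and $\nabla E$ gain a factor $d_0^{-\beta}$. So does the first bound in (c), and integration in $v$ gives (d). ∎

## 4. The Lipschitz estimate

**Proposition 4.1.** *There is an absolute constant $c_0>0$ such that the following holds when $\eta$ is small in terms of $\beta$. If $E,E'$ are $\beta$-admissible and $\frac12\le b\le\frac34$, then*
$$\|\chi_T(\mathcal M(E)-\mathcal M(E'))\|_{\mathcal X}\le\Lambda^{-c_0\beta}T^{-b}\|E-E'\|_{\mathcal Y^b}.$$

*Proof.* By convexity, it suffices to bound the derivative of $\mathcal M$ at $E$ in a direction $\dot E=-\nabla\Phi$ with $\|\dot E\|_{\mathcal Y^b}=1$. The terms $E\otimes\dot E$ have $L^2$ norm $O(\varepsilon^{1/2}T^{-1/2-b})$ at scale $T$.

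It remains to test $\int w(v)(\dot f-\dot f^L)dv$, where $w$ is $1$ or $v_iv_j$, against a function $u$ supported at scale $T$ with $\|u\|_*\le1$. Extend $F$ to negative times by free transport.

**Step 1: removing the nonresonant wave.** Put
$$\Theta=D_v^{-1}(1-\Pi_v)\phi\Phi,\qquad \Psi=\Phi-D_v\Theta=(1-\phi)\Phi+\Pi_v\phi\Phi.$$
The functions $\nabla_{x,v}\Theta$ are Schwartz convolutions of $\phi\dot E$. For $S\lessapprox T$, Lemma 2.2(3) gives $\mu\Pi_v\lessapprox|D|+S^{-1}$ near $\operatorname{supp}\phi$. Commuting $\chi_S$ through these smooth multipliers gains $S^{-1}$. Hence
$$\|\chi_S\nabla_{x,v}\Theta\|_2\lessapprox S^{1-b},\qquad \|\chi_S\,\mu\nabla_{x,v}\Psi\|_*\lessapprox S^{-b}. \tag{4.1}$$
Both bounds persist under $v$-derivatives, and the first under $x$-derivatives.

Let $\{A,B\}=\nabla_xA\cdot\nabla_vB-\nabla_vA\cdot\nabla_xB$. Since $E$ is a gradient, the Jacobi identity gives
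$$(D_v+E\cdot\nabla_v)(\dot f-\{\Theta,F\})=\{\Psi-E\cdot\nabla_v\Theta,F\}.$$
The same identity holds for $\dot f^L$, with $(E,F)$ replaced by $(0,\mu)$.

The local term $\int w\{\Theta,f\}dv$ has norm $\lessapprox\varepsilon^{1/2}T^{-b-\beta}$, by one integration by parts in $v$ and Lemma 3.2(d). All other terms have the form
$$\int dz\iint_{s<t}u(t,X(t))\,w(V(t))\,h(s,X(s),V(s))\cdot\Xi(s)\,ds\,dt. \tag{4.2}$$
Here $dz$ is Liouville measure on trajectories, and $h$ is $\mu\nabla_x$ or $\mu\nabla_v$ applied to $\Psi-E\cdot\nabla_v\Theta$. Correspondingly, $\Xi$ is $\nabla_vF/\mu$ or $-\nabla_xF/\mu$ along the trajectory.

**Step 2: averaging along trajectories.** For a function of time, write $[e]=\|e\|_{\dot H^{-\theta}(\mathbb R)}$. Indicators of intervals are uniformly bounded multipliers on $\dot H^{\pm\theta}$, because $\theta<\frac12$ [18]. Hence functions of bounded variation are multipliers too. For any interval $J$ of length $O(T)$, Plancherel's theorem gives
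$$\Big|\iint_{t-s\in J}e_0(t)e_1(s)\,ds\,dt\Big|\lessapprox[e_0][e_1]. \tag{4.3}$$

Trajectories with $d_0\sim\varrho$ meet $\operatorname{supp}\chi_S$ only if $\varrho\lessapprox S$, and only during an interval $I$ on which $d(s)\gtrapprox S$. If $h(t,x)$ has spatial frequencies $\lesssim\lambda$, where $\lambda\ge1$, we claim that
$$\int_{d_0\sim\varrho}[1_Ih(s,X(s))]^2dz\lessapprox\lambda(\varrho/S)^2\|h\|^2_{\dot H^{-\theta}(\mathbb R^4)}. \tag{4.4}$$

For straight lines,
$$\int_B\int[h(s,x_0+sv)]^2dx_0\,dv=C\int|\widehat h|^2\int_B|\tau+k\cdot v|^{-2\theta}dv\,d\zeta. \tag{4.5}$$
For $B=\{|v|\le r_0\}$ with $r_0\lessapprox1$, the inner integral is $\lessapprox r_0^2|\zeta|^{-2\theta}$. On $t\sim S'$, the projective map $(t,x)\mapsto(S'^2/t,S'x/t)$ turns these lines into lines with velocity $x_0/S'$. It preserves the measure on lines, and it preserves the localized Sobolev norms up to factors $\lessapprox1$. Taking $r_0\approx\varrho/S'$ proves (4.4) for lines, without the factor $\lambda$. When $\varrho\gtrapprox S$, use (4.5) directly.

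For trajectories, split $I$ into $\lambda$ equal intervals $I_j$. On each, label a trajectory by its tangent line $\ell$ at an endpoint. This labelling preserves measure, and $Y=X-\ell$ has variation $\lessapprox\lambda^{-1}$. Use a reproducing kernel $k_\lambda$:
$$h(s,\ell+Y)=\int h(s,\ell+\xi)\,k_\lambda(Y(s)-\xi)\,d\xi. \tag{4.6}$$
The last factor has $BV$ norm $\lessapprox\lambda^3\langle\lambda\xi\rangle^{-10}$. So the straight-line bound applies on $I_j$. Moreover,
$$\sum_j\|1_{I_j}h\|^2_{\dot H^{-\theta}}\lesssim\|h\|^2_{\dot H^{-\theta}}.$$
Indeed, the dual inequality follows from the multiplier property and the difference-quotient formula for $\dot H^\theta$, since each difference involves at most two intervals. Cauchy–Schwarz in $j$ proves (4.4).

Smooth dependence of $h$ on $v$ is handled by a Fourier series, since $V$ has bounded variation. Summing (4.4) over frequencies, the part of (4.2) with $d_0\sim\varrho$ and input $\chi_Sh$ is
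$$\lessapprox\frac{\varrho^2}{TS}\,\sup_z\|\Xi\|_{BV(I)}\,\|\chi_Sh\|_*. \tag{4.7}$$
There is a further factor $\lambda^{-1/5}$ if $u$ or $h$ has spatial frequencies above $\lambda$.

By (3.4) and Lemma 3.2, the two coefficients $\Xi$ have $BV$ norms $\lessapprox S/\varrho$ and $\lessapprox\varepsilon^{1/2}S^{1/2}/\varrho$ respectively. At scale $S$,
$$\|\nabla_x(E\cdot\nabla_v\Theta)\|_*\lessapprox\varepsilon^{1/2}S^{-1/2-b},\qquad \|\mu\nabla_v(\Psi-E\cdot\nabla_v\Theta)\|_*\lessapprox S^{-b}.$$
These terms therefore contribute $\lessapprox\varepsilon^{1/2}T^{-1}$.

Only $h=\mu\nabla_x\Psi$ remains. We must estimate the difference between (4.2) and its free counterpart.

**Step 3: reductions.** For this $h$, the bound (4.7) is $(\varrho/T)S^{-b}$. Let $c$ be a small absolute multiple of $\beta$. With an error $\lessapprox T^{-b}\Lambda^{-c/5}$, we remove spatial frequencies above $\Lambda^c$, and smoothly cut $h$ off to $\langle x-sv\rangle\ge T\Lambda^{-c}$.

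For the rest of this proof, $\lesssim$ allows factors $\Lambda^{Cc}$, and we omit the common factor $T^{-b}$. Now $d\gtrsim T$, and kicks are $\lesssim\varepsilon^{1/2}/T$. By (4.6), changing the trajectories and coefficients by a small amount in $BV$ changes (4.2) by at most that amount.

In particular, the difference from the free form is $\lesssim\varepsilon^{1/2}$. We may thus assume $T\ge\Lambda^{1/2}$, so that $f_0$ is negligible on these trajectories. Put $\delta=T^{-\beta/40}$. It suffices to gain $\delta^{1/2}$.

**Step 4: short time lags or low frequencies.** Suppose that $t-s\le\delta T$, or that $u$ has frequencies $|k|\le2\delta$. Divide the range of $s$ into intervals $J$ of length $\delta T$, with left endpoints $t_J$.

For $s\in J$, replace the trajectory by its tangent line at $t_J$, and freeze $\Xi$ at $t_J$. This costs a factor $\delta$. In the factor $h$, and in $u$ at short lags, the deviation is $\lesssim\delta$. For low-frequency $u$, the gain comes from $\nabla u$.

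After subtracting the free form, the coefficient is $\nabla_vf(t_J)/\mu$. Integrate by parts in $v$, holding the position at time $t_J$ fixed. The derivative costs $\delta T$, while $|f|/\mu\lesssim1/T$. This again gives $\delta$. Summing over $J$ loses only $\delta^{-1/2}$, so these parts are $\lesssim\delta^{1/2}$.

**Step 5: echoes.** Now $t-s\ge\delta T$, and $u$ has frequencies $|k|\ge\delta$. Partition the variables $((x-sv)/T,v)$ smoothly into cubes $Q$ of side $\delta^{40}$. Their variation along a trajectory is $\lesssim T^{-1/2}$. So the cutoffs and velocity factors may be evaluated at any convenient time.

If the central line of $Q$ has a resonance with $|y|\le6y_0$ before time $4T$, call it $(s_Q,x_Q)$ and put $n_Q=x_Q/|x_Q|$. Otherwise put $s_Q=\infty$. For trajectories in $Q$ and $|\alpha|\le5$, Lemma 3.1 gives two improvements:

- The integral of $\nabla^\alpha E$ over an interval at distance at least $\delta^{30}T$ from $s_Q$ is $\lesssim\delta^{30}/T$.
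- For a unit vector $e\perp n_Q$, the integral of $e\cdot\nabla\nabla^\alpha E$ over any interval is $\lesssim\delta^{30}/T$.

For the second, write $e\cdot\nabla=e\cdot L/s-(e\cdot\varpi)\partial_t$. Since $\varpi$ is radial, $|e\cdot\varpi|\lesssim\delta^{30}$ near $s_Q$.

For $t\le s_Q+\delta T$, label trajectories at time zero. By the first improvement, Lemma 3.2(b) and (3.4), trajectories and coefficients differ from the free ones by $\lesssim\delta$ in $BV$. This part is acceptable.

For $t\ge s_Q+\delta T$, we bound the perturbed form; the same argument bounds the free one. Split $u=\sum u_j$ into frequency sectors of aperture $\delta^{16}$ with axes $n_j$. Let $u_Q^\parallel$ be the sum of the $O(1)$ pieces whose axes are near $\pm n_Q$, and put $u_Q^\perp=u-u_Q^\parallel$.

*The parallel part.* Fix $j$. Every line associated with $j$ passes within $\lesssim\delta^{16}T$ of the axis $\mathbb Rn_j$ at its time $s_Q$. Split $u_j$ smoothly according to whether the distance from this axis is below or above $\delta^8T$.

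If the line meets the inner region at a time $t\ge s_Q+\delta T$, its transverse velocity is $\lesssim\delta^7$. Divide the outer region into azimuthal sectors of angle $\delta^8$. Each line meets $\lesssim1$ of them. Each sector confines the transverse velocity to a strip of width $\lesssim\delta^8$.

Apply (4.5) to each piece, integrating first in $v\cdot n_j$. Since $|k\cdot n_j|\gtrsim\delta$, summation gives
$$\sum_Q\int_Q[1_{t\ge s_Q+\delta T}\,u_Q^\parallel(t,x_0+tv)]^2dx_0\,dv\lesssim\delta^7. \tag{4.8}$$
By (4.3) and (4.6), the parallel part is acceptable.

*The transverse part.* Label trajectories by their tangent lines $z=(x_0,v)$ at time $2T$. By (4.6), it suffices to treat
$$\int dz\iint u_Q^\perp(t,x_0+tv)\,h(s,x_0+sv)\,m(t,s,z)\,ds\,dt, \tag{4.9}$$
with the same restrictions on $s,t$. The coefficient $m$ contains $\Xi$, the reproducing kernels and the cutoffs.

Put $Y=X-\ell$ and $U=V-v$. By Lemma 3.2(b), up to two derivatives of $(Y,TU)$ in $\nabla_{x_0}$ and $T^{-1}\nabla_v$ are $\lesssim1$. If one derivative is perpendicular to $n_Q$, they are $\lesssim\delta^{30}$. Indeed, every forcing term then contains a perpendicular derivative of $E$ or of $Y$.

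The flow is symplectic, so $\nabla_vF=\{X(s),F\}$ and $-\nabla_xF=\{V(s),F\}$ can be computed in the variables $z$. Consequently,
$$|\partial_t^i\partial_s^jm|\lesssim T^{-i-j}\qquad(i,j\le1), \tag{4.10}$$
and a perpendicular derivative gains $\delta^{30}$.

For each $s$, change variables by $z\mapsto z+(-s\xi,\xi)$ with $\xi\perp n_Q$. This fixes the argument of $h$ and shifts that of $u_Q^\perp$ by $(t-s)\xi$. Average in $\xi$ against a Schwartz function of integral one and width $\delta^{-20}/T$, whose Fourier transform is supported in the ball of radius $\delta^{20}T$.

The average of $u_Q^\perp$ vanishes, because $(t-s)|k\wedge n_Q|\ge\delta^{18}T$ on its spectrum. We may therefore replace $m$ in (4.9) by the average of
$$m(t,s,z)-m(t,s,z-(-s\xi,\xi)).$$
This difference satisfies (4.10) with an extra factor $\delta^{10}$. A function satisfying (4.10) is a bounded superposition of products of indicators of intervals. So (4.3), (4.4) and (4.8) bound the sum over $Q$ by $\delta^{10}$.

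Taking $c$ to be a sufficiently small absolute multiple of $\beta$ completes the proof. ∎

## 5. Regularity along the phase

Let $\kappa(y)$ be smooth, equal to $0$ for $|y|\le2y_0$ and to $1$ for $|y|\ge3y_0$. Put
$$\mathcal Z=\{(|p|/t)L_j,\ \kappa t\partial_t,\ \partial_t\}.$$
These vector fields extend smoothly to $\mathbb R^4\setminus\{0\}$, with $\varpi=0$ and $\kappa=1$ for $t\le0$.

A *word* is a composition of *heavy letters*, taken from $\mathcal Z$, and *light letters* $\partial_{x_j}$. In an *$R$-adapted* word, the heavy letters are instead $(1-\chi(t/R))Z$ with $Z\in\mathcal Z$, and $\chi(t/R)\langle p\rangle\partial_{x_j}$.

An admissible field is **$R$-structured** at scale $T$ if the following holds for $t\le4T$. For each $R$-adapted word $\mathsf Z$ with $n\le N+1$ letters, of which $j\le N$ are heavy, both the supremum and the kick size of $\mathsf ZE$ are at most $\Lambda^{C\eta(n+1)}R^j$.

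**Proposition 5.1.** *If $E$ is $R$-structured, then*
$$|Z^\alpha\mathcal M(E)|\le(\Lambda^{C\eta}R)^{|\alpha|}\qquad(Z\in\mathcal Z,\ 1\le|\alpha|\le N)$$
*wherever $|p|\sim T$, $t\gtrapprox T$ and $t\ge2R$.*

*Proof.* In this region we may use $L_j$ instead of $(|p|/t)L_j$. Use the variables $(t,x_0,v,s)$, and put
$$\ell(s)=x_0+sv,\qquad p=(t,\ell(t)),\qquad q=(s,\ell(s)),\qquad y(s)=v+x_0/s.$$
Call a function a *coefficient* if it is $\lessapprox1$, and each application of $t\partial_t$, $\langle x_0\rangle\partial_{x_0}$, $\partial_v$ or $\langle s\rangle\partial_s$ costs a factor $\lessapprox1$.

We lift each $Z$ to a vector field $\Gamma$ in these variables. It will move $p$ by $Z$, and move every $q$ by a combination of heavy letters with such coefficients.

*The lift.* Write $L_j$ or $\kappa t\partial_t$ as $Z=t\,h(y)\partial_t+te\cdot\nabla$. Let $y_*$ be the point of $v+\mathbb Rx_0$ in $|y|\le8y_0$ where $v\cdot\varpi=1$, if there is one. It is unique and depends smoothly on $(v,x_0/|x_0|)$. Put
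$$c_*=\chi_*\int_0^1x_0\cdot\nabla h\big(y(t)+\lambda(y_*-y(t))\big)\,d\lambda,\qquad A(s)=s\,h(y(t))+c_*(1-s/t).$$
Here $\chi_*$ is a smooth cutoff. It equals one when $|y_*|\le6y_0$ and $|x_0|\ge2$, and it vanishes unless $|y_*|\le7y_0$ and $|x_0|\ge1$.

When $\chi_*=1$, the function
$$\Delta(s)=h(y(s))-A(s)/s$$
is the error in the linear interpolation of $h$ at $y(t)$ and $y_*$. The zero of $r$ at $y_*$ is simple. So $\Delta/r$ is a coefficient on $|y(s)|\le5y_0$, $s\ge R$, and it vanishes at $s=t$. When $\chi_*\ne1$ the same is true, since then $|r|\gtrsim1$ there. (We may assume $R$ is large.)

Let $\chi_c(y)$ equal one on $|y|\le4y_0$ and be supported in $|y|\le5y_0$. Vary the line and its parameter by
$$\dot\ell(s)=se-A(s)v,\qquad \dot s=A(s)+s\Delta(s)\big(\chi_c/r+1-\chi_c\big).$$
Since $A$ is affine, $\dot\ell=\dot x_0+s\dot v$, and $\dot x_0/\langle x_0\rangle$ and $\dot v$ are coefficients. By (3.3), the point $q$ moves by
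$$\dot\ell\cdot\nabla+\dot sD_v=Z(q)+\chi_c\frac\Delta r\,v\cdot L+(1-\chi_c)\,s\Delta\,v\cdot\nabla. \tag{5.1}$$
Where $\kappa=1$, the field $|q|\nabla$ is a combination of elements of $\mathcal Z$. So (5.1) has the required form. At $s=t$ it equals $Z(p)$.

For $Z=\partial_t$, take $\dot\ell=-v$ and $\dot s=1$. In all cases, finally multiply $\dot s$ by $1-\chi(s/R)$. Since $|\dot\ell|\lessapprox\langle q\rangle$, the variation of $q$ is now a combination of $R$-adapted heavy letters. The resulting field $\Gamma$ is tangent to both $s=0$ and $s=t$.

*Differentiating the trajectories.* Write the backward trajectory as $(\ell+Y,v+U)$. Then
$$Y'=U,\qquad U'=E(s,\ell+Y),\qquad Y(t)=U(t)=0.$$
The commutator $[\partial_s,\Gamma]$ is a coefficient times $\partial_s$. Moving a heavy letter from $q$ to $q+(0,Y)$ produces terms $O(Y)\partial$, in which $\partial_t$ carries the cutoff $1-\chi(s/R)$.

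Thus $(\Gamma^\alpha Y,\Gamma^\alpha U)$ solves the system in Lemma 3.2(b), with zero terminal data. The term $f_1$ consists of coefficients times lower derivatives of $U$. The term $f_2$ is a sum of expressions
$$(\text{coefficient})\cdot(\mathsf ZE)(s,X(s))\prod_{i=1}^j\Gamma^{\alpha_i}Y,\qquad 1\le|\alpha_i|<|\alpha|.$$
Here $\mathsf Z$ has at most $n_0=|\alpha|-\sum|\alpha_i|$ heavy letters and at most $n_0+j$ letters. The coefficient may depend smoothly on $Y$.

We claim that, for a large absolute constant $C_2$,
$$|\Gamma^\alpha Y|+d\,|(\Gamma^\alpha Y)'|+d\,|\Gamma^\alpha U|\le\Lambda^{C_2\eta(2|\alpha|-1)}R^{|\alpha|}.$$
Inductively, the factors multiplying $\mathsf ZE$ have controlled variation on each interval $[0,d_0],[d_0,2d_0],\dots$. So Lemma 3.2(a) and (b) bound the contribution of each term by
$$\Lambda^{C\eta(n_0+j+1)+C_2\eta(2|\alpha|-2n_0-j)}R^{|\alpha|}.$$
Either $n_0\ge1$ or $j\ge2$. Hence $2n_0+j-1\ge(n_0+j+1)/3$, and the induction closes.

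Finally, for any integrand $J(p,v)$,
$$Z\int J\,dv=\int(\Gamma+\operatorname{div}_v\dot v)J\,dv,$$
where the divergence is taken at fixed $p$ and is a coefficient. Iterate this with $J=w(v)F_0(X(0),V(0))$. The weights in (1.2) absorb the powers of $x_0$. The moments of $f^L$ are treated in the same way with $Y=0$, and $E\otimes E$ by the Leibniz rule. ∎

## 6. The field generated by a source

An **$(S,R)$-atom**, with $R\le S$, is a function $m$ supported in $t\ge0$, $S/2\le\langle p\rangle\le2S$. If $R<S$, we also require
$$\operatorname{supp}m\subset\{t\ge SR^{-\eta}\},\qquad |Z^\alpha m|\le R^{|\alpha|}\quad(Z\in\mathcal Z,\ |\alpha|\le N).$$
Put $b_1=(1+c_1)/2$. Let $\mathfrak B(\varepsilon')$ be the set of $M$ that have decompositions into atoms with
$$\chi_SM=\sum_{S^\sigma\le R\le S}m_{S,R},\qquad \|m_{S,R}\|_{\mathcal X}\le\varepsilon'S^{-1/2}R^{-a}, \tag{6.1}$$
and that satisfy
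$$\|P_{>\lambda}M\|_{\mathcal X^{b_1}}\le\varepsilon'\lambda^{-N}\qquad(\lambda\ge1). \tag{6.2}$$
This set is closed in $\mathcal X^{b_1}$, as one sees by taking weak limits of atoms.

Fix $M\in\mathfrak B(C\varepsilon)$. Project each atom onto $|k|\lesssim(S/\varepsilon)^\eta$, and add the remainders to $m_{S,S}$. By (6.2), their sum is negligible together with many spatial derivatives. So spatial derivatives of atoms cost only powers of $(S/\varepsilon)^\eta$.

Call an atom *rough* if $S\lessapprox R$. We count the pieces $\chi_SM^{\rm in}$ as rough atoms. Their time singularity is harmless: $\phi$ smooths it, and at high frequency $K/D=K+O(|\zeta|^{-4})$, where $\partial_tK$ has a kernel bounded in $t$ for each $k$.

### Four facts about regular functions

Call $u$ *$R$-regular* if $|\mathsf Zu|\le\Lambda^{C+C\eta n}R^j$ for all words with $n\le2N$ letters, of which $j\le N$ are heavy. The following facts hold up to negligible errors.

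**(F1) Interpolation.** The factor $\Lambda^C$ can be replaced by $\|u\|_\infty$, and the corresponding statement holds in $L^2$. This follows by iterating the Landau–Kolmogorov inequality $\|Zu\|^2\lesssim\|u\|(\|Z^2u\|+\|u\|)$, since $C/N\le\eta$.

**(F2) Convolution.** Let an integrable kernel have width $\varrho\ll|p|$, and let each of its derivatives cost $\nu$. It maps $R$-regular functions to $(R+\varrho\nu)$-regular ones. Indeed, $Z(p)-Z(q)=O(|p-q|)$, and this difference can be put on the kernel. For $P_{\le\lambda}$, leave the resulting $\partial_t$ on the function.

**(F3) Sobolev inequality.** Let $u$ be $R$-regular and supported in $|p|\sim S$, $t\gtrapprox S$. For every $y$ and every $|\xi|\le S^{3/4}$,
$$\int|u(s,\xi+sy)|^2ds\lessapprox(R/S)^3\|u\|_2^2,\qquad \|u\|_\infty\lessapprox(R/S)^{3/2}\|u\|_{H^1}.$$
Inside the cone, use the coordinates $(\psi,y)$. The $L_j$ span the $y$-derivatives and the Jacobian is comparable to $S^3$, so Sobolev's inequality in $y$ and (F1) give the first bound. Where $\kappa=1$, use time slices instead. The second bound follows by integrating along a ray.

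**(F4) Low spatial frequencies.** Let $u$ be $R'$-regular with support as in (F3). Let $u_\nu$ be its part with $|\zeta|\sim\nu$, where $\nu\ge\Lambda^\eta R/S$. Then
$$\|\chi(R|k|/|\tau|)u_\nu\|_2\lessapprox(R'/R)^{3/2}\|u_\nu\|_2.$$

To prove this, assume $R'\le R$ and split $u_\nu$ smoothly at
$$|x|\sim\varrho:=\Lambda^{C\eta}\max\{R'/\nu,\ (S/\nu)^{1/2},\ S/R\}.$$
On the outer part, either $L$ or $\kappa t\partial_t$ applied to $\tau t+k\cdot x$ has size $\gtrapprox\nu|x|$. Each integration by parts in the Fourier integral gains $(R'+S/|x|)/(\nu|x|)$, so this part is negligible. On the inner part, Bernstein's inequality and (F3) give the factor
$$\min(1,\varrho\nu/R)^{3/2}\min(1,\varrho R'/S)^{3/2}.$$
For each of the three possible values of $\varrho$, this is $\lessapprox(R'/R)^{3/2}$.

### A single atom

**Lemma 6.1.** *Let $m$ be an $(S,R)$-atom. Let $n(\zeta)$ satisfy $|n|\lesssim|\zeta|$ and $|\nabla n|\lesssim1$. For $S\le S'\le\infty$,*
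$$\|n(1-\phi)Hm\|_{\mathcal Y_T}\lesssim\min(1,S/T)\|m\|_{\mathcal X},$$
$$\|\chi(t/S')\,n\phi Hm\|_{\mathcal Y_T}\lesssim T^{-1/2}\min(1,S'/T)^{1/2}S^{1/2}\|m\|_{\mathcal X}.$$
*In particular, $\mathcal G:\mathcal X^{b_1}\to\mathcal Y^{1/2}$ is bounded, and $P_{>\lambda}\mathcal G$ has norm $O(\lambda^{-1/2})$.*

*Proof.* The symbols $n(1-\phi)H\Upsilon^{-2}$ and $n\phi DH\Upsilon^{-2}$ are $O(\langle\zeta\rangle^{-1/2})$. So the corresponding operators map $\mathcal X$ to its dual. They also do so with the weight $\langle p\rangle$, by one differentiation in $\zeta$ and Hardy's inequality in $\mathbb R^4$. This gives the factor $\min(1,S/T)$.

For the wave $u=n\phi Hm$, Plancherel's theorem in $x$ gives
$$\|u(t)\|_{L^2_x}+(S+|t|)^{-1}\|xu(t)\|_{L^2_x}\lesssim S^{1/2}\|m\|_{\mathcal X},$$
with rapid decay as $t\to-\infty$. This controls the last term of $\mathcal Y_T$. It also controls the commutators of $\phi$ and $\phi D$ with $\chi(t/S')$, which gain $1/S'$. ∎

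**Lemma 6.2.** *For an atom $m$ of $M+M^{\rm in}$, put $W_m=G*m$ and $u_m=\nabla(1-\phi)Hm$. For $|\alpha|\le20$,*
$$|\partial^\alpha W_m|\lesssim(S/\varepsilon)^{C\eta}\,\varepsilon R^{3/2-a}(S+|p|)^{-3/2}, \tag{6.3}$$
$$|\nabla^\alpha u_m|\lesssim(S/\varepsilon)^{C\eta}\,\varepsilon R^{3/2-a}S^{-2}(1+|p|/S)^{-5}. \tag{6.4}$$
*Both functions are $R$-regular, except for $u_m$ in the region $t\lessapprox R$ when $m$ is rough. If $\mu(v)\ge\langle p\rangle^{-1/20}$, then $|\Pi_v\partial^\alpha W_m|\lessapprox\varepsilon R^{3/2-a}\langle p\rangle^{-7/4}$.*

*Proof.* Split the kernel of $(1-\phi)H$ dyadically. For pieces of width $\ll|p|$, use (F2). For the others, let the derivatives fall on the kernel. This gives the regularity of $u_m$.

At scale $S$, (6.4) follows from (F3), or from the ordinary Sobolev inequality for rough atoms. Elsewhere it follows from the bound $|p|^{-5}$ on the kernel of $\nabla(1-\phi)H$.

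For $W_m$, first restrict $m$ to frequencies $|\zeta|\sim1$, so that $\|m\|_2\lesssim\|m\|_{\mathcal X}$. The Schwartz part of $G$ is treated like $u_m$. For rough atoms, Cauchy–Schwarz gives (6.3), and differentiating the kernel gives regularity.

For the other atoms, write
$$q=(s,x'),\qquad l=t-s,\qquad y'=\frac{x-x'}l,\qquad \xi=x-ty'=x'-sy'=\frac tl\Big(x'-\frac stx\Big).$$
Let $Z$ be $L_j$ or $\kappa t\partial_t$. Since $Z\psi=0$ on $|y|\le y_0$, there is a smooth function $c_Z$ with
$$Z_p\psi(p-q)=c_Z(x/t,y')\cdot\xi,\qquad Z_q\psi(p-q)=-c_Z(x'/s,y')\cdot\xi.$$
There are also combinations $\tilde L_j$ of the $Z_q$ with $\tilde L_j\psi(p-q)=\xi_j$. Inside the cone this uses the invertibility of $\varpi'$. Outside it, use $\kappa s\partial_s$.

The vector field
$$Z_p+Z_q-\big(c_Z(x/t,y')-c_Z(x'/s,y')\big)\cdot\tilde L$$
annihilates $\psi(p-q)$ and moves $p-q$ by $\lessapprox l$. Integrating by parts with it transfers $Z_p$ to $m$. This proves that $W_m$ is $R$-regular.

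Integration by parts with $\tilde L$ alone restricts the convolution to $|\xi|\lessapprox R+(st/l)^{1/2}$. Here and in the rest of this paragraph, losses are powers of $S/\varepsilon$ only. With $z=x'-sx/t$, two regions remain.

- If $|z|\lessapprox lR/t$, Cauchy–Schwarz gives $(R/t)^{3/2}S^{1/2}\|m\|_2$.
- If $|z|\lessapprox(sl/t)^{1/2}$, then $l^{-3/2}\lessapprox(S/t)^{3/2}\langle z\rangle^{-3}$. Integrate in $s$ by (F3), and then in $z$. This gives the same bound, up to $\log S$.

This proves (6.3).

Finally, by Lemma 2.2(3), the symbol $\Pi_v\phi H$ and its gradient are $O(\mu^{-3})$. At scale $T$, the $H^1$ norm of $\Pi_v\partial^\alpha W_m$ is therefore $\lesssim\mu^{-3}\varepsilon T^{-1/2}R^{-a}$. Now apply (F2) and (F3). ∎

### The whole field

**Proposition 6.3.** *Let $E=\mathcal G(M+M^{\rm in})$.*

(a) *The fields $E$ and $P_{\le\lambda}E$ are $\sigma/4$-admissible.*

(b) *There is a $1/100$-admissible field $E_0$ with $\|E_0\|_{\mathcal Y^{1/2}}+\|E-E_0\|_{\mathcal Y^{1/2+a\sigma}}\lesssim\varepsilon$.*

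(c) *Fix $T$ and $R$ with $R_1:=\Lambda^{C\eta}R\le T$, where $C$ is a large absolute constant. There is a $\sigma/4$-admissible, $R_1$-structured field $E_R$ with*
$$\|E-E_R\|_{\mathcal Y^{1/2}}\lessapprox\varepsilon R^{-a}.$$
*On $\Omega=\{|p|\sim T,\ t\lesssim TR_1^{-\eta}\}$, it satisfies*
$$\|\nabla^jE_R\|_{L^2_tL^\infty_x(\Omega)}\lessapprox\varepsilon T^{-5/2-a\sigma-j}\qquad(j\le5). \tag{6.5}$$

*Proof.* (a) Since $R\ge S^\sigma$, the sum of (6.4) over all atoms is $O(\varepsilon^{1-C\eta}\langle p\rangle^{-2-\sigma/3})$. Applying $\mathbb Q$ costs only a logarithm and one derivative.

The sum of (6.3) is $O(\varepsilon^{1-C\eta}\langle p\rangle^{-3/2})$. Applying $L$ or $\kappa t\partial_t$ to $W_m$ costs $\lessapprox\min(R,\langle p\rangle)$. Thus
$$\sum_m|LW_m|\lessapprox\varepsilon\langle p\rangle^{1-a},\qquad \sum_m|\partial_tW_m|\lessapprox\varepsilon\langle p\rangle^{-a}\quad\text{for }|y|\ge3y_0.$$
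For the second bound, note that either $t\gtrapprox|p|$, or only atoms with $R\gtrapprox|p|$ contribute.

On the functions $W_m$, the operator $\mathbb Q\operatorname{div}$ is convolution with a kernel of size $O(\langle x\rangle^{-4})$. It preserves all these bounds. Let $W$ be $\mathbb Q\operatorname{div}\sum W_m$, cut off smoothly to $t\ge1$, $|y|\le4y_0$. Then (3.1) and (3.2) hold. Convolution with the kernel of $P_{\le\lambda}$ does not affect the argument.

(b) Set
$$E_0=\sum_m\big(1-\chi(t/(S+R^{10}))\big)\,\mathbb Q\operatorname{div}\phi Hm.$$
Only atoms with $R\le t^{1/10}$ occur. So the two sums displayed in (a) improve to $t^{-3/2+1/20}$ and $t^{-5/2+1/20}$, which gives admissibility. The norm bounds follow by summing Lemma 6.1, with $S'=S+R^{10}$.

(c) Let $M_R$ be $P_{\le\Lambda^\eta}$ applied to the sum of the atoms with second index $R'\le R$. By Lemma 6.1 and (6.2),
$$\|E-\mathcal GM_R\|_{\mathcal Y^{1/2}}\lessapprox\varepsilon R^{-a}.$$
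We must still remove the oscillating Coulomb tail. Put
$$\mathfrak c_{T'}=\chi(R|k|/|\tau|)\big(1-\chi(T'|\zeta|/(\Lambda^\eta R))\big),$$
$$E_R=\mathcal GM_R-\sum_{R_1/4\le T'\le8T}\big(\chi(t/T')-\chi(2t/T')\big)\,\mathfrak c_{T'}\mathcal GM_R.$$

*The error.* On the support of $\mathfrak c_{T'}$, one has $|k|\lesssim|\zeta|/R$. At times $t\sim T'$, the functions $(1-\phi)Hm$, $\phi DHm$ and $\phi Hm$ are $R'$-regular and concentrated in $|x|\lessapprox T'$. Apply (F4), and Lemma 6.1 with $n=|\zeta|$. The part removed from one atom has $\mathcal Y_{T'}$ norm
$$\lessapprox R^{-1}(R'/R)^{3/2}\cdot\varepsilon T'^{-1/2}R'^{-a}.$$
A $\zeta$-derivative of the multiplier costs at most $T'$, so at larger scales $T''$ we gain $T'/T''$. The total error is $\lessapprox\varepsilon R^{-5/2}$.

*Structure.* At times $t\sim T'\ge R_1/4$, decompose $(1-\mathfrak c_{T'})\mathbb Q$. The part with $|\zeta|\lessapprox R/T'$ yields an $R$-regular function, including its spatial tail. It contains none of the wave.

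The other parts have $|\zeta|\sim\nu$ and $|k|\sim\nu/R''$ with $R''\lesssim R$. Their kernels are integrable and have width $R''/\nu\ll T'$. By (F2), they produce $\max(R',R'')$-regular functions. The corresponding wave pieces have amplitude $\varepsilon T'^{-3/2}R'^{3/2-a}/R''$, up to the loss in (6.3).

So the sums in (a) converge as before, and $E_R$ is admissible. By (F1), the same bounds hold after applying any word, with the allowed factor $\Lambda^{C\eta n}R^j$. At top order, an extra derivative of the wave costs at most $\Lambda^2\le\Lambda^{\eta N}$.

Using $\nabla=L/t-\varpi\partial_t$, any word applied to $\partial_tW$ has the form $\partial_tW'+t^{-1}W''$. Here $W'$ involves words of no greater length, and $W''$ involves at most one extra $L$. Lemma 3.1 then bounds the kicks.

For $t\lesssim R_1$, only spatial letters are needed. In $|x|\lessapprox R$ they cost $\lessapprox R$, by the frequency cutoff. Farther out, the field is a Coulomb tail, smooth at scale $|x|$.

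*The far region.* By the supports of the atoms and Lemma 2.2, $HM_R$ is negligible for $|x|\gtrsim\Lambda^{\eta^2}(\langle t\rangle R^\eta+R)$. So on $\Omega$, the field $E_R$ comes only from the tail of the kernel of $\mathbb Q\operatorname{div}$. This tail has size $T^{-4}$ and is smooth at scale $T$.

At each scale $T'\lesssim T$, the function $(1-\phi)HM_R$ has $L^2$ norm $\lessapprox\varepsilon T'^{-a\sigma}$. Of the wave, only frequencies $|k|\lessapprox1/T'$ contribute. By (F4), they have norm $\lessapprox\varepsilon/T'$. The relevant $L^2_tL^1_x$ norm is therefore $\lessapprox\varepsilon T^{3/2-a\sigma}$, which gives (6.5). ∎

## 7. Proof of the theorem

The free moments satisfy
$$|\partial^\alpha\mathcal M(0)|\lesssim\varepsilon\langle p\rangle^{-3-|\alpha|}(\langle t\rangle/\langle p\rangle)^N\qquad(t>0,\ |\alpha|\le N).$$
Truncating them to $t\ge SR^{-\eta}$ shows that $\mathcal M(0)\in\mathfrak B(C_1\varepsilon)$ for some $C_1$.

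Let $M\in\mathfrak B(2C_1\varepsilon)$ and $E=\mathcal G(M+M^{\rm in})$, and put $\mathcal N(E)=\mathcal M(E)-\mathcal M(0)$. We claim that
$$\mathcal N(E)\in\mathfrak B(\varepsilon^{1+c_1/4}). \tag{7.1}$$

**Size.** Apply Proposition 4.1 to the pair $(E_0,0)$ with $\beta=1/100$, and to $(E,E_0)$ with $\beta=\sigma/4$. Since $c_0/100>a\sigma+c_1$,
$$\|\chi_T\mathcal N(E)\|_{\mathcal X}\lesssim\varepsilon\Lambda^{-c_1}T^{-1/2-a\sigma}. \tag{7.2}$$

**Atomic decomposition.** For $T^\sigma\le\tilde R<T$, we construct a $(T,\tilde R)$-atom $n_{\tilde R}$ with
$$\|\chi_T\mathcal N(E)-n_{\tilde R}\|_{\mathcal X}\lessapprox\varepsilon\Lambda^{-c_1}T^{-1/2}\tilde R^{-a}. \tag{7.3}$$
Fix a large absolute constant $C_3$. If $\tilde R\le\Lambda^{C_3\eta}T^\sigma$, take $n_{\tilde R}=0$ and use (7.2). Otherwise choose $R\sim\Lambda^{-C_3\eta}\tilde R$, and set
$$n_{\tilde R}=\chi_T\,\big(1-\chi(t\tilde R^\eta/T)\big)\,\mathcal N(E_R).$$
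By Propositions 5.1 and 6.3(c), this is an atom, with room to spare in the pointwise bounds. Proposition 4.1 bounds $\chi_T(\mathcal N(E)-\mathcal N(E_R))$ as required.

It remains to bound the part of $\mathcal N(E_R)$ that was cut off. Its backward trajectories stay in $\Omega$. By (6.5) and Lemma 3.2(b), there
$$|\nabla_x^j\nabla_vf|\lessapprox\varepsilon\mu\,T^{-2-a\sigma-j}\qquad(j\le1).$$
Integrate $D_vg=-E_R\cdot\nabla_vf$. The nonlinear parts of the moments of $g$ have $L^2$ norm $\lessapprox\varepsilon^2T^{-2-2a\sigma}$, and their first space-time derivatives gain $1/T$. By interpolation, their $\mathcal X$ norm is $\lessapprox\varepsilon^2T^{-5/2-2a\sigma}$.

The term $E_R\otimes E_R$ has $L^2(\Omega)$ norm $\lessapprox\varepsilon^{3/2}T^{-3}$. Since $\tilde R\le T$ and $a=2+\sigma$, this proves (7.3). Successive differences of the $n_{\tilde R}$, together with the final remainder, give (6.1).

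**High frequencies.** Put $\delta=c_1/(4N+4)$ and $\lambda_1=\lambda(\lambda\Lambda)^{-\delta}$. Let $E'=P_{\le\lambda_1}E$, or $E'=0$ if $\lambda_1<1$. By Lemma 6.1 and Proposition 4.1,
$$T^{1/2}\|\chi_T(\mathcal N(E)-\mathcal N(E'))\|_{\mathcal X}\lesssim\varepsilon\Lambda^{-c_1}\lambda_1^{-N-1/2}\le\varepsilon\Lambda^{-3c_1/4}\lambda^{-N}.$$

For $j\ge1$, the field $\nabla^jE'$ has kicks of size $O(\varepsilon^{1/2}\lambda_1^{j-1})$. Differentiate its trajectories in $x$ and apply Lemma 3.2(b) inductively. These bounds are uniform in $v$, and for small $\varepsilon_0$ they give
$$|\nabla^n\mathcal N(E')|\lesssim\Lambda^C(\Lambda^{\delta/2}\lambda_1)^n\qquad(n\le N_0).$$
Hence $P_{>\lambda}\chi_T\mathcal N(E')=O(\Lambda^C(\lambda\Lambda)^{-\delta N_0/2})$. For $N_0$ large, this proves (6.2) and so (7.1).

**The fixed point.** The map $M\mapsto\mathcal M(\mathcal G(M+M^{\rm in}))$ therefore preserves $\mathfrak B(2C_1\varepsilon)$. By Lemma 6.1 and Proposition 4.1, its Lipschitz constant in $\mathcal X^{b_1}$ is $O(\varepsilon^{c_1/2})$. It has a fixed point, which gives a global classical solution by Lemma 2.1.

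**Decay.** By (7.1) and the proof of Proposition 6.3(a), the field $\mathcal G\mathcal N(E)$ and its gradient are
$$O(\varepsilon^{1+c_1/4-C\eta}\langle p\rangle^{-3/2}).$$
The remaining field $\mathcal G(\mathcal M(0)+M^{\rm in})$ is linear in $f_0$. Its bound for $\varepsilon=\varepsilon_0$ thus scales to $C\varepsilon\langle p\rangle^{-3/2}$. This proves the pointwise estimates for $E$ and $\rho=\operatorname{div}E$.

The part $(1-\phi)E$ is $O(\langle p\rangle^{-2})$, so it tends to zero in $L^2_x$. The wave of each atom has $L^2_x$ norm $O(\varepsilon R^{-a})$, and this is summable over all atoms. Each wave tends to zero in $L^2_x$, by Lemma 2.2(2) and dominated convergence. Hence $\|E(t)\|_{L^2}\to0$.

**Scattering.** Let $t'\ge t$ with $t$ large, and compare $F(t',x+t'v,v)$ with $F(t,x+tv,v)$. If $|x|\ge t^{1/2}$ or $|v|\ge\log t$, both are within $O(t^{-1/3})$ of $\mu(v)$, by Lemma 3.2(a).

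Otherwise $y(s)$ is close to $v$ for $s\ge t$, so $r\ge\frac12$ inside the cone. By Lemma 3.1, the kicks after time $s$ are $O(\varepsilon^{1/2}s^{-1-\sigma/5})$. The backward trajectory from $(t',x+t'v,v)$ therefore satisfies
$$|X(t)-x-tv|+t|V(t)-v|\lesssim\varepsilon^{1/2}t^{-\sigma/5}.$$
By Lemma 3.2(c), the two values of $F$ differ by $O(t^{-\sigma/6})$, uniformly in $t'$. This gives $F_\infty$ and completes the proof. ∎
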